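\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_\tau}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[fifth order KdV equation]{On the fifth order KdV equation: finite time blow-up and density of blow-up data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that real valued smooth solutions of the fifth order KdV equation
\[
\partial_tu+\px^5u+c_1\px u\px^2u+c_2u\px^3u=0,\qquad x\in\R,
\]
need not be global. If $-\frac85<c_1/c_2<-\frac75$, there is a solution with Schwartz initial data whose $L^2$ and $L^\infty$ norms blow up in finite time, with a self-similar profile. Moreover, data with finite lifespan are dense in every $H^s(\R)$. The same holds for an unbounded set of further ratios $c_1/c_2$.
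\end{abstract}

\maketitle

\section{Introduction}

The fifth order member of the KdV hierarchy,
\begin{equation}\label{lax}
\partial_tu+\px^5u+20\px u\px^2u+10u\px^3u+30u^2\px u=0,
\end{equation}
is completely integrable, and its conservation laws bound every Sobolev norm of a smooth solution for all time. Equations with the same derivative nonlinearities but other coefficients occur as higher order models of water waves. We study the initial value problem considered by Kwon \cite{Kw},
\begin{equation}\label{fifth}
\begin{cases}
\partial_tu+\px^5u+c_1\px u\px^2u+c_2u\px^3u=0,\qquad u:\R_t\times\R_x\to\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
with real constants $c_1,c_2$.

Local well-posedness of \eqref{fifth} in $H^s(\R)$ is due to Ponce \cite{Po} for $s\ge4$, to Kwon \cite{Kw} for $s>\frac52$, and to Kenig and Pilod \cite{KP} and Guo, Kwak and Kwon \cite{GKK} for $s\geq2$. T.~Kato \cite{Ka} reached $s=-\frac14$ under a condition on the low frequencies. The solutions are global in $H^2$ in the Hamiltonian case $c_1=2c_2$ \cite{KP,GKK}, and \eqref{lax} is globally well-posed in $H^{-1}$ \cite{BKV,KKL}. All these global results rest on conservation laws. In general one only has
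\[
\frac{d}{dt}\int u^2=(c_1-2c_2)\int(\px u)^3 ,
\]
and the question is whether the local solutions can actually break down. As far as we know, no real valued example was known for any $c_1,c_2$. Our first result provides one for an open set of coefficients. We write $H^\infty=\bigcap_sH^s(\R)$.

\begin{theorem}\label{main}
Let $c_2\ne0$ and $-\frac85<c_1/c_2<-\frac75$. There are $T>0$, $\beta\in(0,\frac15)$, an odd function $U\in H^\infty\setminus\{0\}$ and a real valued solution $u\in C([0,T),H^\infty)$ of \eqref{fifth} such that $u(t)$ is a Schwartz function for each $t\in[0,T)$ and
\[
(T-t)^{1-3\beta}\,u\big(t,(T-t)^\beta\,\cdot\,\big)\longrightarrow U\qquad\text{in every }H^s\text{ as }t\to T.
\]
In particular,
\[
\|u(t)\|_{L^\infty}\sim(T-t)^{-1+3\beta},\qquad \|u(t)\|_{L^2}\sim(T-t)^{-1+\frac72\beta}.
\]
For $x\neq0$ the limit $u_*(x)=\lim_{t\to T}u(t,x)$ exists, and
\[
u_*(x)=(c+o(1))\,\mathrm{sgn}(x)\,|x|^{3-1/\beta}\qquad\text{as }x\to0,\quad\text{with }c\ne0.
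\]
\end{theorem}

The ratios leading to blow-up are not confined to a bounded set, and every exponent $\beta\in(0,\frac15)$ occurs.

\begin{theorem}\label{second}
Let $\beta\in(0,\frac15)$ and let $n\ge1$ be an integer. There is $m\in(2n-1,2n+1)$ such that the conclusion of Theorem~\ref{main} holds, with this $\beta$, whenever $c_1=-mc_2\neq0$.
\end{theorem}

Equation \eqref{fifth} is invariant under $u\mapsto\lambda^2u(\lambda^5t,\lambda x)$. For small $\lambda$ this turns our solution into one with $\|u_0\|_{H^s}\sim\lambda^{3/2}$ and lifespan $\lambda^{-5}T$. So the bound $T\gtrsim\|u_0\|_{H^s}^{-10/3}$ of \cite[Theorem 1.1]{Kw} is optimal for small data. In fact, blow-up occurs arbitrarily close to every datum.

\begin{theorem}\label{dense}
Let $c_1,c_2$ be as in Theorem~\ref{main} or Theorem~\ref{second}, and let $s\ge0$. The data $u_0\in H^\infty$ whose solution does not exist for all $t>0$ are dense in $H^s(\R)$.
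\end{theorem}

We do not determine all ratios for which blow-up occurs. Some restriction besides $c_1\neq2c_2$ is needed. For instance, when $c_1/c_2=-\frac12$ the norm $\|\px^2u\|_{L^2}$ is conserved, so $\frac d{dt}\|u\|^2_{L^2}\lesssim\|u\|_{L^2}^{5/4}$, and solutions are global by \cite{KP}. We also do not address the stability of the blow-up, and our method does not allow a cubic term $u^2\px u$.

For real valued generalized KdV equations, blow-up is known for the $L^2$-critical and slightly supercritical powers \cite{MM,Ko}, where the profile is close to a soliton. There are also explicit singular solutions of integrable equations, such as the complex valued ones in \cite{BVW} and those which Hirota's formula gives for the Sawada--Kotera equation. The mechanism here is different. Scaling suggests $\beta=\frac15$. When $\beta<\frac15$, the solution is so large compared with its length scale that $\px^5u$ is negligible, and $U$ is a self-similar profile of
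\begin{equation}\label{third}
\partial_tu+c_1\px u\px^2u+c_2u\px^3u=0.
\end{equation}
The profile vanishes at the origin, where the dispersion in \eqref{third} degenerates. We find it by shooting in $\beta$. The two ends of the shooting interval are handled by an exact polynomial identity and by a pair of explicit barriers.

The main difficulty is to pass from \eqref{third} to \eqref{fifth}. Degenerate dispersion typically causes ill-posedness \cite{ASWY,JO}, and the local theory for \eqref{fifth} gives no estimate that is uniform in our regime. The obstruction is the term $\int\px u\,(D^{s+1}v)^2$ in the $H^s$ energy estimate, which Kwon removed by a correction that is small only when the fifth derivative dominates. However, the coefficient of this term vanishes at the single regularity
\[
s=\tfrac32-c_1/c_2 .
\]
At this regularity the energy estimate does not involve the fifth derivative at all. All higher norms are then recovered from modified energies, at the cost of powers of $T-t$. We absorb these powers by constructing an approximate solution to infinite order and solving backward from the blow-up time.

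Several ideas come from earlier work. The modified energy is Kwon's, iterated as in \cite{KP2}. A distinguished Sobolev exponent for degenerate dispersion appears in \cite{JO}. Solving backward by compactness goes back to Merle \cite{Me}, and it is combined with a high order ansatz in \cite{CMZ}. Treating the highest derivative as a perturbation of a smooth self-similar profile is the strategy of \cite{MRRS,OP}, and \cite{MRRS} also selects smooth profiles between consecutive resonances of a singular point. Similarity solutions of equations like \eqref{third} are discussed in \cite{GP}.

Section~\ref{notation} fixes notation and proves the cancellation just described. Section~\ref{menergy} shows that approximate solutions are close to exact ones. The profile is constructed in Section~\ref{profile}, and the linearized equation is solved in Section~\ref{linear}. Theorems~\ref{main} and \ref{second} are proved in Section~\ref{proofs}, and Theorem~\ref{dense} in Section~\ref{density}.

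\section{Notation and preliminaries}\label{notation}

We write $X\lesssim Y$ for $X\le CY$, and $\la y\ra=(1+y^2)^{1/2}$. Primes denote spatial derivatives. The class $S^p$ consists of the smooth functions with $|f^{(k)}(y)|\lesssim_k\la y\ra^{p-k}$ for all $k\geq 0$.

Replacing $u$ by $c_2u$, we may take $c_2=1$ and $c_1=-m$. Throughout, $m>1$. We use the backward time $\tau=T-t$, in which the equation reads
\begin{equation}\label{res}
\cR(u):=-\pt u+\px^5u+B(u,u)=0,\qquad B(f,g):=fg'''-mf'g''.
\end{equation}
For $0<\beta<\frac15$ we put
\[
\alpha=1-3\beta,\qquad\theta=\frac\alpha\beta=\frac1\beta-3>2,\qquad\nu=1-5\beta=\beta(\theta-2)>0 .
\]

We use the following local theory \cite{Po,Kw,KP}. For $u_0\in H^\infty$ there is a unique solution of \eqref{fifth} in $C([-T,T],H^\infty)$, where $T$ is a nonincreasing function of $\|u_0\|_{H^4}$. The solution depends continuously on $u_0$ in $H^s$ for each $s\ge4$.

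\begin{lemma}[Cancellation]\label{cancel}
Let $\sigma=m+\frac32$. For real valued $a,f\in H^\infty$,
\[
\big|\la B(a,f)+B(f,a),f\ra_{H^\sigma}\big|\lesssim\|a\|_{H^{2\sigma+4}}\|f\|_{H^\sigma}^2 .
\]
\end{lemma}

\begin{proof}
Let $n(\xi,\eta)=\xi^3+\eta^3-m\xi\eta(\xi+\eta)$ and $G(\xi,\eta)=\la\xi+\frac\eta2\ra^{2\sigma}n(\xi-\frac\eta2,\eta)$. The inner product is a constant multiple of
\[
\iint G(\xi,\eta)\,\widehat a(\eta)\,\widehat f(\xi-\tfrac\eta2)\,\widehat f(-\xi-\tfrac\eta2)\,d\xi d\eta .
\]
We symmetrize in $\xi$. Since $G(-\xi,\eta)=-G(\xi,-\eta)$, this replaces $G$ by its odd part $G_o$ in $\eta$. By the choice of $\sigma$,
\[
\partial_\eta G(\xi,0)=\sigma\xi^4\la\xi\ra^{2\sigma-2}-(m+\tfrac32)\xi^2\la\xi\ra^{2\sigma}=-\sigma\xi^2\la\xi\ra^{2\sigma-2}.
\]
For $|\eta|\le|\xi|$ we have $|\partial_\eta^3G|\lesssim\la\xi\ra^{2\sigma}$, so Taylor's formula gives $|G_o|\lesssim\la\eta\ra^3\la\xi\ra^{2\sigma}$. For $|\eta|\ge|\xi|$ we have $|G_o|\lesssim\la\eta\ra^{2\sigma+3}$. In both cases
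\[
|G_o|\lesssim\la\eta\ra^{2\sigma+3}\la\xi-\tfrac\eta2\ra^\sigma\la\xi+\tfrac\eta2\ra^\sigma,
\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Modified energy}\label{menergy}

Fix $\beta\in(0,\frac15)$, $T\le1$ and an integer $K\ge2\sigma+4$. A real valued $\bar u\in C^1((0,T],H^\infty)$ is called an \emph{approximate solution} if, for every $k$,
\[
M_k:=\sup_\tau\|\tau^\alpha\bar u(\tau,\tau^\beta\,\cdot\,)\|_{H^k}<\infty,\qquad
r_k:=\sup_\tau\tau^{-k}\|\cR(\bar u)(\tau)\|_{H^k}<\infty .
\]

\begin{proposition}\label{energy}
For each $k$ there are $k'$ and $C_k$, depending only on $k,m,\beta$ and on upper bounds for the $M_j$, with the following property. Let $u$ be an $H^\infty$ solution of \eqref{res} on $[\tau_0,\tau_1]\subset(0,T]$ and let $v=u-\bar u$. If $v(\tau_0)=0$ and $\|v\|_{H^K}\le1$ on $[\tau_0,\tau_1]$, then
\begin{equation}\label{apriori}
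\|v(\tau)\|_{H^k}\le C_kr_{k'}\tau^k\qquad\text{on }[\tau_0,\tau_1].
\end{equation}
\end{proposition}

\begin{proof}
With $a=\bar u+\frac12v$ and $\cR=\cR(\bar u)$,
\begin{equation}\label{veq}
\pt v=\px^5v+B(a,v)+B(v,a)+\cR .
\end{equation}
The function $\tau^\alpha a(\tau,\tau^\beta\cdot)$ is bounded in $H^K$, because $\alpha>\beta/2$. Let
\[
E(\tau)=\int\la\tau^\beta\xi\ra^{2\sigma}|\widehat v|^2d\xi .
\]
The term $\px^5v$ does not contribute to $dE/d\tau$, and the derivative of the weight contributes $O(E/\tau)$. By Lemma~\ref{cancel} in the variable $x/\tau^\beta$, the bilinear terms contribute $O(\tau^{-\alpha-3\beta}E)=O(E/\tau)$. Hence
\[
\frac{dE}{d\tau}\le\frac C\tau E+2E^{1/2}\|\cR\|_{H^\sigma}.
\]
Gronwall's inequality gives, for all large $j$,
\begin{equation}\label{low}
\|v(\tau)\|_{L^2}\le E(\tau)^{1/2}\lesssim_jr_j\tau^j .
\end{equation}

We turn to the higher norms, and may assume $k\geq10$. We have $\|u'''\|_{L^\infty}\lesssim\tau^{-1}$ and $\|u\|_{W^{5,\infty}}+\|\pt u\|_{L^\infty}\lesssim\tau^{-C}$. Write $v_j=\px^jv$. For $k-2\le j\le k$, differentiating \eqref{veq} gives
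\[
\pt v_j=\px^5v_j+uv_{j+3}+(j-m)u'v_{j+2}+b_ju''v_{j+1}+d_ju'''v_j+H_j+\px^j\cR ,
\]
with constants $b_j,d_j$. Here $H_j$ is a linear combination of terms $v_i\,\px^{j+3-i}\bar u$ with $i\le j-1$ and terms $v_iv_{j+3-i}$ with $4\le i\le j-1$. By the Gagliardo--Nirenberg inequality, $\|H_j\|_{L^2}\lesssim\tau^{-C}\|v\|_{H^{j-1}}$.

We write $\simeq$ for equality up to terms of size
\begin{equation}\label{adm}
\tau^{-1}\|v\|_{H^k}^2+\tau^{-C}\|v\|_{H^k}\big(\|v\|_{H^{k-1}}+\|\cR\|_{H^k}\big).
\end{equation}
We integrate by parts, using in particular
\begin{equation}\label{kato}
2\int\phi\,g\,\px^5g=-5\int\phi'(g'')^2+5\int\phi'''(g')^2-\int\phi^{(5)}g^2 .
\end{equation}
With $e_k=8-2k+2m$, this yields
\begin{align*}
\frac d{d\tau}\int v_k^2&\simeq-2(k-\sigma)\int u'v_{k+1}^2,\\
\frac d{d\tau}\int uv_{k-1}^2&\simeq-5\int u'v_{k+1}^2+e_k\int uu'v_k^2,\\
\frac d{d\tau}\int u^2v_{k-2}^2&\simeq-10\int uu'v_k^2 .
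\end{align*}
The third functional is needed because $uu'$ is much larger than $\tau^{-1}$. It follows that the modified energy
\[
E_k=\int v_k^2-\tfrac25(k-\sigma)\Big(\int uv_{k-1}^2+\frac{e_k}{10}\int u^2v_{k-2}^2\Big)
\]
satisfies $dE_k/d\tau\simeq0$. We now use $\|v\|_{H^{k-1}}\le\|v\|_{H^k}^{1-1/k}\|v\|_{L^2}^{1/k}$ and Young's inequality, in \eqref{adm} and in the definition of $E_k$. We obtain
\[
\|v\|_{H^k}^2\lesssim E_k+C\tau^{-C}\|v\|_{L^2}^2,\qquad
\frac{dE_k}{d\tau}\le\frac C\tau E_k+C\tau^{-C}\big(\|v\|_{L^2}^2+\|\cR\|_{H^k}^2\big).
\]
Since $E_k(\tau_0)=0$, Gronwall's inequality and \eqref{low} with $j$ large give \eqref{apriori}.
\end{proof}

\begin{proposition}\label{exist}
Let $\bar u$ be an approximate solution with $C_Kr_{K'}T^K\le\frac12$. Then there is a solution $u\in C((0,T],H^\infty)$ of \eqref{res} such that $v=u-\bar u$ satisfies \eqref{apriori} on $(0,T]$ for every $k$.
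\end{proposition}

\begin{proof}
Let $\tau_n\to0$, and let $u^n$ be the solution with $u^n(\tau_n)=\bar u(\tau_n)$. For $\tau\geq\tau_n$, Proposition~\ref{energy} improves the bound $\|u^n-\bar u\|_{H^K}\le1$ to $\|u^n-\bar u\|_{H^K}\le\frac12$. By continuity and the local theory, $u^n$ exists on $[\tau_n,T]$ and satisfies \eqref{apriori} there. The equation then bounds $\pt u^n$ in every $H^k$, locally uniformly in $\tau>0$. By the Arzel\`a--Ascoli theorem a subsequence converges locally uniformly, with all spatial derivatives. The limit solves \eqref{res} and satisfies \eqref{apriori}. By the equation it is continuous in $H^\infty$.
\end{proof}

\section{The blow-up profile}\label{profile}

The function $\tau^{-\alpha}V(x/\tau^\beta)$ solves $\pt u=B(u,u)$ exactly when
\begin{equation}\label{Veq}
\alpha V+\beta yV'+B(V,V)=0 .
\end{equation}
We call $V$ a \emph{profile} if it is an odd solution of \eqref{Veq} in $S^{-\theta}$, with $V'(0)=-1$, $V<0$ on $(0,\infty)$, and $y^\theta V(y)\to-c_*<0$ as $y\to\infty$.

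\begin{proposition}\label{prof}
(a) For each $m\in(\frac75,\frac85)$ there is $\beta\in(0,\frac15)$ for which a profile exists.

(b) For each $\beta\in(0,\frac15)$ and $n\ge1$ there is $m\in(2n-1,2n+1)$ for which a profile exists.
\end{proposition}

\subsection{Preliminaries}
We work with $W=-V$, and for the moment allow any $\alpha>0$ and $\beta\ge0$. The equation is
\begin{equation}\label{Weq}
WW'''-mW'W''=Q,\qquad Q:=\alpha W+\beta yW' .
\end{equation}
Its left side equals $(WW''-\frac{m+1}2W'^2)'$. So $W=\sum_{n\ge0}w_ny^{2n+1}$, with $w_0=1$, is a formal solution if and only if, for $n\geq1$,
\begin{equation}\label{rec}
(2n+1)(2n-1-m)\,w_n=\rho_n,
\end{equation}
where
\[
\rho_n=\frac{\alpha+(2n-1)\beta}{2n}w_{n-1}+\frac12\sum_{\substack{i+j=n\\ i,j\ge1}}\big[(m+3)(2i+1)(2j+1)-(2n+1)(2n+2)\big]w_iw_j .
\]
If $m$ is not an odd integer, this determines all $w_n$. In particular
\[
w_1=-\frac{\alpha+\beta}{6(m-1)}<0 .
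\]
For $n>m$ we get $|w_n|\le C(|w_{n-1}|+\sum|w_i||w_j|)$. Hence, for a larger $C$, the series $\sum_{n\geq1} w_nz^n$ is majorized by the analytic solution of $M=C(z+zM+M^2)$, $M(0)=0$. The constant $C$ depends only on bounds for $m,\alpha,\beta$ and for finitely many initial $w_n$. So $W$ is analytic near $0$ and depends continuously on the parameters.

Let $(0,Y)$ be the maximal interval on which this solution exists and is positive. With $Z=mW''+\beta y$ and $\gamma=m\alpha+\beta$, equation \eqref{Weq} has the equivalent forms
\begin{equation}\label{forms}
W'''=\alpha+\frac{W'}WZ,\qquad(W^{-m}W'')'=W^{-m-1}Q,\qquad(W^{-m}Z)'=\gamma W^{-m}.
\end{equation}
The last one shows that, if $Y<\infty$, then $W$ cannot stay between two positive constants as $y\to Y$.

We say that $W$ is of
\begin{itemize}
\item \emph{type U} if $W'>0$ and $W''>0$ at some point of $(0,Y)$;
\item \emph{type D} if $Q<0$ and $W''<0$ at some point of $(0,Y)$.
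\end{itemize}
Note that $Q<0$ forces $W'<0$, and that $Q'=(\alpha+\beta)W'+\beta yW''$. Together with \eqref{forms}, this shows that each pair of inequalities persists once it holds. So the two types exclude each other. Both are open conditions on the parameters.

\begin{lemma}\label{notU}
If $W$ is not of type U, there is $y_1\in(0,Y)$ such that $W'>0$ on $(0,y_1)$, $W''(y_1)<0$, and $W'<0$ on $(y_1,Y)$.
\end{lemma}

\begin{proof}
At a point where $W'\ge0$ and $W''\ge0$ we have $W'''\ge\alpha$, which leads to type U. So $W''<0$ wherever $W'\ge0$, and it suffices to show that $W'$ has a zero. If it has none, $W$ is increasing and concave. Then $Y=\infty$, $W''$ is integrable, and $0<W'/W\le1/y$. Thus $W'''\ge\alpha+mW''/y$, and $W''\to+\infty$. This is a contradiction.
\end{proof}

\subsection{The borderline solution}

\begin{lemma}\label{border}
If $\beta>0$ and $W$ is of neither type, then $Y=\infty$. Moreover, with $\theta=\alpha/\beta$, as $y\to\infty$,
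\begin{equation}\label{tail}
y^\theta W\to c_*>0,\qquad W'=O(y^{-\theta-1}),\qquad W''\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $W$ is not of type D, we have $Q\ge0$ wherever $W''<0$. Suppose that $W''<0$ on all of $(y_1,Y)$. Then $y^\theta W$ is nondecreasing there, so $Y=\infty$. This is impossible for a positive, concave, decreasing function. Hence $W''(y_2)=0$ for some $y_2>y_1$. By \eqref{forms}, $W^{-m}W''$ is nondecreasing wherever it is negative. So $W''\ge0$ on $(y_2,Y)$.

On this interval $Z\ge\beta y$, and $W''$ is integrable because $W'<0$. The last equation in \eqref{forms} gives
\[
W^m=CZ\exp\Big(-\gamma\int_{y_2}^y\frac{dz}{Z}\Big).
\]
So $W$ is bounded below on bounded intervals, and $Y=\infty$. Since $W''\geq0$ is integrable and $W'''\le\alpha$, we have $W''\to0$. Also $\frac1{\beta y}-\frac1Z=\frac{mW''}{\beta yZ}$ is integrable. Therefore $y^{\gamma/\beta-1}W^m=(y^\theta W)^m$ has a positive limit. The bound on $W'$ follows from convexity.
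\end{proof}

\begin{lemma}\label{maxp}
Assume \eqref{tail}. For real constants $a,b$ let
\[
\cM g=-Wg''+aW'g'+(\beta y+bW'')g .
\]
If $g$ is polynomially bounded and $\cM g=O(y^{p+1})$ as $y\to\infty$, then $g=O(y^p)$.
\end{lemma}

\begin{proof}
For large $y$ the coefficient of $g$ is positive, and $\cM y^q=(\beta+o(1))y^{q+1}$ for each $q$. Choose $q$ with $g=o(y^q)$. For large $R$ and $C$, the maximum principle gives $|g|\le Cy^p+\epsilon y^q$ on $[R,\infty)$ for every $\epsilon>0$.
\end{proof}

\begin{lemma}\label{symbol}
In the situation of Lemma~\ref{border}, the odd extension of $W$ belongs to $S^{-\theta}$.
\end{lemma}

\begin{proof}
By \eqref{forms} and \eqref{tail}, every derivative of $W$ is polynomially bounded. Let $k\ge2$ and differentiate \eqref{Weq} $k-1$ times. For suitable $a,b$, this expresses $\cM W^{(k)}$ as a linear combination of $W^{(k-1)}$ and of products $W^{(i)}W^{(j)}$ with $i+j=k+2$ and $i,j\le k-1$. By induction these are $O(y^{-\theta-k+1})$. Lemma~\ref{maxp} gives $W^{(k)}=O(y^{-\theta-k})$.
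\end{proof}

\subsection{The two ends of the shooting interval}

\begin{lemma}\label{endU}
If $\alpha=1$, $\beta=0$ and $\frac75<m\le2$, then $W$ is of type U.
\end{lemma}

\begin{proof}
Write $p=W'$ and $h=W''$, so that $h'=1+mph/W$. Then
\[
W^m\big(W^{-m}\,W^ip^jh^l\big)'=(i+(l-1)m)W^{i-1}p^{j+1}h^l+jW^ip^{j-1}h^{l+1}+lW^ip^jh^{l-1}.
\]
Let $c=\frac{11-5m}{2(m^2-1)}$ and
\[
\Phi=h\Big(p^2-\frac{2Wh}{m+1}\Big)^2+\frac{Wp^3}{m-1}-cW^2ph+\frac{cW^3}{3-m}.
\]
Applying the preceding formula to the six monomials of $\Phi$, we find
\begin{equation}\label{Phi}
(W^{-m}\Phi)'=\frac{(5m-7)(m+5)}{2(m-1)(m+1)^2}\,W^{2-m}h^2\ge0 .
\end{equation}
(At $m=\frac75$ this is a first integral, which reflects a solvable case of the Emden--Fowler equation; see \cite{PZ}.) Since $h=-\frac y{m-1}+O(y^3)$, we have $\Phi=O(y^3)$ at the origin. So $W^{-m}\Phi$ is positive and nondecreasing on $(0,Y)$.

Suppose that $W$ is not of type U. On $(y_1,Y)$ put $X=-p^3/W^2>0$ and $b=Wh/p^2$. Then $X'=p^4W^{-3}(2-3b)$ and $\Phi=W^3\phi(X,b)$, where
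\[
\phi(X,b)=X^2b\Big(1-\frac{2b}{m+1}\Big)^2-X\Big(\frac1{m-1}-cb\Big)+\frac c{3-m}.
\]
The function $(y_0-y)^3/(18m-6)$, $y<y_0$, is a decreasing solution of \eqref{Weq} with $b=\frac23$ and $X=X_*:=\frac9{2(3m-1)}$. Applying \eqref{Phi} to it shows that $\phi(X_*,\frac23)<0$. Furthermore, $\phi$ is concave in $b$ for $b\le\frac23$, and
\[
\partial_b\phi(X_*,\tfrac23)=X_*\frac{(2-m)(m+5)}{(m-1)(m+1)^2}\ge0 .
\]
Hence $\phi(X_*,b)<0$ for all $b\le\frac23$. At a first point where $X=X_*$ we would have $X'\ge0$, so $b\le\frac23$ and $\Phi<0$. Therefore $X<X_*$, that is,
\begin{equation}\label{slope}
|p|\lesssim W^{2/3}\qquad\text{on }(y_1,Y).
\end{equation}

If $W$ decreases to a positive limit, then $Y=\infty$, and $(W^{-m}h)'=W^{-m}$ gives $h\to\infty$. This contradicts $p<0$. So $W\to0$, and $\Phi/W^3\gtrsim W^{m-3}\to\infty$. Now $\Phi/W^3$ is a cubic polynomial in $h/W^{1/3}$ with a fixed positive leading coefficient, and by \eqref{slope} its other coefficients are bounded. Thus $h/W^{1/3}\to+\infty$. Since $p(y)^2\ge2\int_y^Y|p|h$, it follows that $p^2/W^{4/3}\to\infty$. This contradicts \eqref{slope}.
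\end{proof}

\begin{lemma}\label{endD}
If $\alpha=\frac25$, $\beta=\frac15$ and $1<m<\frac85$, then $W$ is of type D.
\end{lemma}

\begin{proof}
Let $\mu=m-1\in(0,\frac35)$, and put
\[
r=1-\frac{yW'}W,\qquad\Omega=-\frac{y^2W''}W,\qquad\chi=-\frac{\beta y(3-r)}{\mu W''}.
\]
Then $Q=\beta W(3-r)$. Let $I=(0,y_2)$ be the maximal interval on which $W''<0$ and $r<3$. On $I$ we have $\Omega,\chi>0$. With a dot denoting $y\frac d{dy}$, equation \eqref{Weq} gives
\begin{equation}\label{sys}
\begin{gathered}
\dot r=\Omega-r+r^2,\qquad\dot\Omega=\Omega\big(2-\mu(\chi-1+r)\big),\\
\frac{\dot\chi}\chi=r+\mu(\chi-1+r)-\frac{\dot r}{3-r}.
\end{gathered}
\end{equation}
We claim that, on $I$,
\begin{equation}\label{barrier}
\Omega>\omega(r):=3r-\tfrac65r^2,\qquad\chi<\kappa(r):=1+\tfrac23r+\tfrac13r^2+\tfrac16r^3 .
\end{equation}
Near the origin $r=-2w_1y^2+O(y^4)$ is positive, and
\[
\chi=1+\chi_1r+O(r^2),\qquad\Omega=3r+\omega_2r^2+O(r^3).
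\]
Substitution in \eqref{sys} gives
\[
\chi_1=\frac{1+3\mu}{3(2-\mu)}<\frac23,\qquad\omega_2=-\frac35\big(1+\mu(1+\chi_1)\big)>-\frac65 .
\]
So \eqref{barrier} holds for small $y$. Up to and including a first point of failure, $r>0$ and
\begin{equation}\label{cons}
\dot r\ge2r-\tfrac15r^2\ge r,\qquad\mu(\chi-1+r)\le r+\tfrac15r^2+\tfrac1{10}r^3 .
\end{equation}
If $\Omega=\omega(r)$ at that point, then $\dot r=2r-\frac15r^2$ and
\begin{align*}
\dot\Omega-\omega'(r)\dot r&\ge\omega(r)\big(2-r-\tfrac15r^2-\tfrac1{10}r^3\big)-\omega'(r)\big(2r-\tfrac15r^2\big)\\
&=\tfrac3{50}r^3(2-r+2r^2)>0 .
\end{align*}
If $\chi=\kappa(r)$ at that point, then
\begin{align*}
\frac{\dot\chi}\chi-\frac{\kappa'(r)\dot r}{\kappa(r)}&\le2r+\tfrac15r^2+\tfrac1{10}r^3-\big(2r-\tfrac15r^2\big)\Big(\frac1{3-r}+\frac{\kappa'(r)}{\kappa(r)}\Big)\\
&=-\frac{r^2P(r)}{60(3-r)\kappa(r)},
\end{align*}
where
\begin{align*}
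P(r)&=r^5+r^4+20r^3-84r^2+46r+48\\
&=(r+1)(r^2-3)^2+(26r+12)(r-\tfrac74)^2+\big(r^2-\tfrac58r+\tfrac94\big)>0 .
\end{align*}
Neither case is possible at a first point of failure, so \eqref{barrier} holds on $I$.

By \eqref{cons}, $y_2<\infty$. On $I$ the function $y^2W$ increases and $W\le y$, so $y_2<Y$. The bound $\chi<\kappa(3)$ shows that $W''$ cannot vanish at $y_2$ unless $r(y_2)=3$. Hence $Q(y_2)=0$, $W'(y_2)<0$ and $W''(y_2)\le0$. Then $Q'(y_2)<0$, and by \eqref{forms} both $Q$ and $W''$ are negative just beyond $y_2$.
\end{proof}

\subsection{Behavior near the odd integers}

\begin{lemma}\label{reson}
Fix $\alpha,\beta>0$ and $n\ge1$. If $m>2n-1$ is close to $2n-1$, then $W$ is of type D. If $n\ge2$ and $m<2n-1$ is close to $2n-1$, then $W$ is of type U.
\end{lemma}

\begin{proof}
We first show that $\rho_1,\dots,\rho_n>0$ when $m=2n-1$. We have $\rho_1=\frac12(\alpha+\beta)$ and, if $n\geq2$, $\rho_2=\frac{\gamma}{2(m-1)}|w_1|$. Let $3\le k\le n$ and assume $\rho_1,\dots,\rho_{k-1}>0$. By \eqref{rec}, $w_1,\dots,w_{k-1}<0$. Since $2k+2\le m+3$, each bracket in the formula for $\rho_k$ is at least $4(k-1)(m+3)$. Keeping only the terms with $i=1$ or $j=1$, we get
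\[
\rho_k\ge|w_{k-1}|\big(4(k-1)(m+3)|w_1|-(\alpha+\beta)\big)\ge\tfrac13(\alpha+\beta)|w_{k-1}|>0 .
\]

Consequently, as $m\to(2n-1)^\pm$, the coefficients $w_1,\dots,w_{n-1}$ stay bounded while $w_n\to\mp\infty$. Let $\delta=|w_n|^{-1/(2n)}\to0$. The function $\delta^{-1}W(\delta y)$ has the same type as $W$ and solves \eqref{Weq} with parameters $\delta^2\alpha,\delta^2\beta$. By \eqref{rec} and the majorant, it converges near the origin to a solution $W_0=y\mp y^{2n+1}+\cdots$ of $(W_0^{-m}W_0'')'=0$, $m=2n-1$. That is,
\[
W_0''=\mp2n(2n+1)W_0^{2n-1}.
\]
The convergence extends, in $C^2$, to compact intervals on which $W_0>0$. For the lower sign, $W_0'$ and $W_0''$ are positive. For the upper sign, $W_0$ is concave and returns to zero with negative slope. Shortly before that, $W_0''<0$ and $\alpha W_0+\beta yW_0'<0$. These strict inequalities pass to the approximating functions.
\end{proof}

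\begin{proof}[Proof of Proposition~\ref{prof}]
For (a), let $\beta$ range over $[0,\frac15]$, with $\alpha=1-3\beta$. The two types define disjoint open subsets of this interval. By Lemmas~\ref{endU} and \ref{endD}, one contains $0$ and the other contains $\frac15$. So for some $\beta\in(0,\frac15)$ the solution is of neither type. By Lemmas~\ref{border} and \ref{symbol}, $V=-W$ is a profile. For (b), let $m$ range over $(2n-1,2n+1)$ and use Lemma~\ref{reson} in the same way.
\end{proof}

\section{The linearized equation}\label{linear}

Let $V=-W$ be a profile. The linearization of \eqref{Veq} is
\begin{align*}
\cL f&=\alpha f+\beta yf'+B(V,f)+B(f,V)\\
&=-Wf'''+mW'f''+(\beta y+mW'')f'+(\alpha-W''')f .
\end{align*}
It commutes with the reflection $y\mapsto-y$, so statements about $y\to+\infty$ also apply to $y\to-\infty$.

\begin{lemma}\label{reg}
Let $\lambda\in\R$ and $p>(\lambda-\alpha)/\beta$. Suppose that $f$ is smooth, $f$ and $f'$ are polynomially bounded, and $F:=(\cL-\lambda)f\in S^p$. Then $f\in S^p$.
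\end{lemma}

\begin{proof}
By the equation, $(W^{-m}f'')'$ is polynomially bounded for $y\geq1$. Hence so is $f''$, and then so is every derivative of $f$. Suppose that $f=O(y^q)$ with $q\ge p$. Differentiate the equation $k-1$ times, $k\ge1$. For suitable $a,b$, this expresses $\cM f^{(k)}$ as a linear combination of $F^{(k-1)}$, $f^{(k-1)}$ and the products $W^{(k+2-j)}f^{(j)}$, $j\le k-1$. By Lemma~\ref{maxp} and induction on $k$, $f\in S^q$.

The equation now gives $\beta yf'+(\alpha-\lambda)f=O(y^{q_1})$ with $q_1=\max(p,q-1)$. Since $q_1>(\lambda-\alpha)/\beta$, integration gives $f=O(y^{q_1})$. After finitely many such steps we reach $q=p$.
\end{proof}

We have no information on the location of the eigenvalues of $\cL$, so we allow logarithmic terms. For $\lambda\in\R$, let $\mathcal P_\lambda$ be the space of polynomials in a variable $\ell$ whose coefficients are real functions lying in $S^p$ for every $p>(\lambda-\alpha)/\beta$.

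\begin{proposition}\label{solve}
For each $\lambda_0\in\R$, the operator $\cL-\lambda_0-\partial_\ell$ maps $\mathcal P_{\lambda_0}$ onto itself.
\end{proposition}

\begin{proof}
It suffices to treat a right side $F\ell^k$, where $F\in S^p$ for all $p>(\lambda_0-\alpha)/\beta$. We first solve
\begin{equation}\label{lin}
(\cL-\lambda)f=F
\end{equation}
for complex $\lambda$ in a disc $|\lambda|<\Lambda$. Here $\Lambda>|\lambda_0|$ is a large constant.

\emph{Large $|y|$.} Choose $q$ with $\beta q\ge4(\Lambda+2)$. Then $F=O(|y|^q)$. With $a=b=m$ in Lemma~\ref{maxp}, equation \eqref{lin} reads
\[
\cM f'=F-(\alpha-\lambda-W''')f .
\]
Take $R$ so large that $|W'''|\le1$, $\beta y+mW''>0$ and $\cM y^{q-1}\ge\frac\beta2y^q$ for $y\ge R$. Given $H=O(y^q)$ and a value $g(R)$, there is a unique polynomially bounded solution of $\cM g=H$ on $[R,\infty)$, and
\[
\|y^{1-q}g\|_{L^\infty}\le\tfrac2\beta\|y^{-q}H\|_{L^\infty}+R^{1-q}|g(R)| .
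\]
Indeed, one solves the Dirichlet problem on $[R,R']$, applies the maximum principle, and lets $R'\to\infty$. Uniqueness follows from Lemma~\ref{maxp} and the maximum principle.

Given $f(R)$ and $f'(R)$, consider the map $f\mapsto f(R)+\int_R^yg$, where $g(R)=f'(R)$ and $\cM g=F-(\alpha-\lambda-W''')f$. It is a contraction on $y^qL^\infty([R,\infty))$, with constant at most $2(\Lambda+2)/(\beta q)\le\frac12$. So there is a unique solution of \eqref{lin} on $[R,\infty)$ with these data and with
\begin{equation}\label{growth}
f=O(|y|^q),\qquad f'=O(|y|^{q-1}),
\end{equation}
and it is analytic in $\lambda$. Thus a solution of \eqref{lin} satisfies \eqref{growth} at $+\infty$ if and only if
\[
L_+(\lambda)f:=f''(R)-A_1(\lambda)f'(R)-A_0(\lambda)f(R)=d_+(\lambda).
\]
Here $A_0,A_1,d_+$ are analytic, $A_0,A_1$ do not depend on $F$, and $d_+=0$ if $F=0$. There is an analogous condition $L_-(\lambda)f=d_-(\lambda)$ at $-R$.

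\emph{The interval $[-R,R]$.} Write $W=y\,e(y)$, where $e$ is smooth and positive. We represent $f$ by $(f(0),f'(0),h)$, with $h=e^{-m}f''$; here $e^{-m}$ means $e(y)^{-m}$. Then
\[
-Wf'''+mW'f''=-e(y)^{m+1}(yh'-mh),
\]
and the other terms of $\cL-\lambda$ involve only $f$ and $f'$. Fix an integer $J>m$, and let $\mathcal X$ be the Banach space of $h\in C^J([-R,R])$ with $yh'\in C^J$. The operator $y\partial_y-m:\mathcal X\to C^J$ preserves the polynomials of degree less than $J$. It is a bijection between the complementary subspaces of functions vanishing to order $J$ at the origin, with inverse
\[
H\mapsto\int_0^1z^{-m-1}H(zy)\,dz .
\]
So it is Fredholm of index zero. The same formula shows that $h\in C^j$ whenever $yh'-mh\in C^j$ with $j\ge J$. The remaining terms are compact. Hence
\[
\mathcal T(\lambda)f=\big((\cL-\lambda)f,\,L_+(\lambda)f,\,L_-(\lambda)f\big)
\]
is an analytic family of Fredholm operators of index zero from $\mathbb C^2\times\mathcal X$ to $C^J\times\mathbb C^2$. By bootstrapping, any $f$ in the domain with $(\cL-\lambda)f$ smooth is itself smooth.

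\emph{Injectivity.} Let $\lambda$ be real with $\lambda<\alpha-2\beta$, and let $\mathcal T(\lambda)f=0$. We may take $f$ real. It extends to a solution of $\cL f=\lambda f$ on $\R$ satisfying \eqref{growth}, and $f\in S^{-2}$ by Lemma~\ref{reg}. An integration by parts in frequency gives $|\la yf',f\ra_{H^\sigma}|\lesssim\|f\|_{H^\sigma}^2$. Together with Lemma~\ref{cancel}, this yields
\[
|\lambda|\,\|f\|_{H^\sigma}^2\le C_0\|f\|_{H^\sigma}^2,
\]
where $C_0$ does not depend on $\Lambda$. So for $\Lambda>C_0+1$ the operator $\mathcal T(\lambda)$ is invertible at some point of the disc. By the analytic Fredholm theorem, $\mathcal T(\lambda)^{-1}$ is meromorphic. We obtain a meromorphic family $f_\lambda$ of solutions of \eqref{lin} on $\R$. It satisfies \eqref{growth} locally uniformly away from its poles.

\emph{Conclusion.} We have $(\cL-\lambda_0-\partial_\ell)(\exp(z\ell)f_{\lambda_0+z})=\exp(z\ell)F$. Hence the real part of
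\[
\operatorname*{Res}_{z=0}\;k!\,z^{-k-1}\exp(z\ell)f_{\lambda_0+z}
\]
is a polynomial $\sum_jf_j\ell^j$ which $\cL-\lambda_0-\partial_\ell$ maps to $F\ell^k$. Its coefficients satisfy \eqref{growth} and
\[
(\cL-\lambda_0)f_j=\delta_{jk}F+(j+1)f_{j+1}.
\]
By descending induction on $j$ they are smooth, and by Lemma~\ref{reg} they belong to $S^p$ for every $p>(\lambda_0-\alpha)/\beta$.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{second}}\label{proofs}

By Proposition~\ref{prof}, it suffices to prove the conclusion of Theorem~\ref{main} whenever a profile $V$ exists for some $m>1$ and $\beta\in(0,\frac15)$.

\subsection{The approximate solution}
Let $y=x/\tau^\beta$ and $p_n=(n\nu-\alpha)/\beta=-\theta+n(\theta-2)$. Note that $p_1=-2$ and $p_n\to\infty$. Set $U_0=V$. By Proposition~\ref{solve} we can choose $U_n\in\mathcal P_{n\nu}$, $n\ge1$, successively so that
\[
(\cL-n\nu-\partial_\ell)U_n=-U_{n-1}^{(5)}-\sum_{\substack{i+j=n\\ i,j\ge1}}B(U_i,U_j).
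\]
The right side belongs to $\mathcal P_{n\nu}$, because
\begin{equation}\label{orders}
p_{n-1}-5=p_i+p_j-3=p_n-1/\beta\qquad(i+j=n).
\end{equation}
The functions $\varphi_n(\tau,x)=\tau^{n\nu-\alpha}U_n(y,\log\tau)$ then satisfy, with $\varphi_{-1}=0$,
\begin{equation}\label{hier}
\pt\varphi_n=\px^5\varphi_{n-1}+\sum_{\substack{i+j=n\\ i,j\geq0}}B(\varphi_i,\varphi_j).
\end{equation}

Put $\varrho=\tau^\beta+|x|$. Let $\cA^p$ be the class of functions on $(0,1]\times[-1,1]$ such that
\[
|\px^kf|\lesssim_{k,\epsilon}\tau^{-\epsilon}\varrho^{p-k}\qquad\text{for all }k\ge0,\ \epsilon>0,
\]
and let $\cA^\infty=\bigcap_p\cA^p$. Then $\cA^p\cA^q\subset\cA^{p+q}$. Since $\la y\ra\sim\varrho/\tau^\beta$, we have $\varphi_n\in\cA^{p_n}$. By \eqref{orders} and \eqref{hier},
\begin{equation}\label{partial}
\pt\varphi_n\in\cA^{p_n-1/\beta},\qquad\cR\Big(\sum_{n<N}\varphi_n\Big)\in\cA^{p_N-1/\beta}.
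\end{equation}

We sum the series by Borel's method. Let $\psi\in C_0^\infty((-1,1))$ equal $1$ near $0$, and let $\psi_\delta=\psi(x/\delta)\psi(\tau/\delta^{1/\beta})$ for $\delta\le1$. The families $\psi_\delta$ and $\pt\psi_\delta$ are bounded in $\cA^0$ and $\cA^{-1/\beta}$, and they are supported in $\varrho\le2\delta$. So, as $\delta\to0$, every seminorm of $\psi_\delta\varphi_n$ in $\cA^{p_n-1}$ and of $\pt(\psi_\delta\varphi_n)$ in $\cA^{p_n-1-1/\beta}$ tends to zero. Choose $\delta_n\le2^{-n}$ so that those with $k\le n$ and $\epsilon=1/(n+1)$ are at most $2^{-n}$, and put
\[
\tilde u=\sum_{n\ge0}\psi_{\delta_n}\varphi_n .
\]
The sum is locally finite for $\tau>0$. For every $N$, the difference $\tilde u-\sum_{n<N}\varphi_n$ lies in $\cA^{p_N}$, and its $\tau$-derivative lies in $\cA^{p_N-1/\beta}$. With \eqref{partial} this gives $\cR(\tilde u)\in\cA^\infty$.

The error now vanishes to infinite order at the point $(\tau,x)=(0,0)$. We next make it vanish to infinite order along the line $\tau=0$. Suppose that $f\in\cA^{-\theta}$ and $\cR(f)\in\tau^{j-1}\cA^\infty$ with $j\geq1$. Then $g=\int_0^\tau\cR(f)\,d\tau'$ belongs to $\tau^j\cA^\infty$, and
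\[
\cR(f+g)=\px^5g+B(f,g)+B(g,f)+B(g,g)\in\tau^j\cA^\infty .
\]
Starting from $f=\tilde u$, we obtain $g_j\in\tau^j\cA^\infty$ with $\pt g_j\in\tau^{j-1}\cA^\infty$ and $\cR(\tilde u+g_1+\dots+g_j)\in\tau^j\cA^\infty$. A second Borel sum
\[
\bar u=\tilde u+\sum_{j\ge1}\psi(\tau/\delta_j')g_j,
\]
with $\delta_j'\to0$ fast enough, satisfies $\cR(\bar u)\in\tau^j\cA^\infty$ for every $j$. Its support in $x$ lies in a compact subset of $(-1,1)$, and we extend it by zero. Then $r_k<\infty$ for all $k$. Moreover,
\begin{equation}\label{close}
\bar u-\varphi_0\in\cA^{-2},\qquad\pt(\bar u-\varphi_0)\in\cA^{-2-1/\beta}.
\end{equation}
For $|x|\ge1$ we have $|\px^k\varphi_0|\lesssim|x|^{-\theta-k}$. Hence $\|\px^k(\bar u-\varphi_0)\|_{L^2(\R)}\lesssim\tau^{-\epsilon-\beta(k+3/2)}$, and after rescaling,
\begin{equation}\label{conv}
\|\tau^\alpha\bar u(\tau,\tau^\beta\,\cdot\,)-V\|_{H^k}\lesssim_{k,\epsilon}\tau^{\nu-\epsilon}.
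\end{equation}
In particular $M_k<\infty$, so $\bar u$ is an approximate solution.

\subsection{The exact solution}
Choose $T$ so small that Proposition~\ref{exist} applies. We get a solution $u=\bar u+v$ on $(0,T]$ with $\|v\|_{H^k}\lesssim_k\tau^k$ for all $k$. By \eqref{conv}, $\tau^\alpha u(\tau,\tau^\beta\cdot)\to V$ in every $H^k$. In the original variables this is the convergence in Theorem~\ref{main}, with $U=V/c_2$. The rates for the $L^2$ and $L^\infty$ norms follow.

Let $0<|x|<1$. We evaluate the first relation in \eqref{close} at $\tau=|x|^{1/\beta}$ and integrate the second over $(0,|x|^{1/\beta})$. This shows that $\bar u-\varphi_0$ has a limit as $\tau\to0$, and that the limit is $O(|x|^{-2-\epsilon})$. Since $\varphi_0\to-c_*\,\mathrm{sgn}(x)|x|^{-\theta}$ and $\theta>2$, the statement about $u_*$ follows. For $|x|\geq1$ the limit is zero.

\subsection{Spatial decay}
It remains to see that $u(\tau)$ is a Schwartz function. We show that, for $p=0,\frac12,1,\dots$ and all $k$,
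\begin{equation}\label{weight}
\sup_{0<\tau\le T}\int\la x\ra^p(\px^kv)^2<\infty .
\end{equation}
This is known for $p=0$. Assume it for some $p$. Let $\eta\geq0$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$, and let $\phi=\eta\la x\ra^{p+1}\la\epsilon x\ra^{-p-1}$. Then $|\phi^{(j)}|\lesssim\la x\ra^p$ for $j\ge1$, uniformly in $\epsilon\in(0,1]$. On the support of $\phi$ we have $u=v$. By \eqref{res}, \eqref{kato} and \eqref{weight},
\[
\frac d{d\tau}\int\phi v^2=O(1)+2\int\phi v^2v'''+m\int(\phi v'')'v^2\lesssim1+\int\phi v^2 .
\]
We integrate from $\tau=0$ and let $\epsilon\to0$. This bounds $\int\la x\ra^{p+1}v^2$. Interpolation with the $H^k$ bounds gives \eqref{weight} for $p+\frac12$. The proof of Theorems~\ref{main} and \ref{second} is complete. \qed

\section{The density of blow-up data}\label{density}

We prove Theorem~\ref{dense}, and may assume $s\ge4$. We keep the solution $u=\bar u+v$, $0<\tau\le T$, of Section~\ref{proofs}. Its initial datum is $u^0:=u|_{\tau=T}$.

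\begin{lemma}\label{glue}
Let $g\in H^\infty$ have a solution which exists for all $t>0$, and let $\epsilon>0$. Then there are $X\in\R$ and an $H^\infty$ datum with lifespan $T$ which is within $2\epsilon$ of $g+u^0(\cdot-X)$ in $H^s$.
\end{lemma}

\begin{proof}
We approximate the value at $t=T$ of the solution issuing from $g$ by a function in $C_0^\infty$, and solve backward. By continuous dependence we get an $H^\infty$ solution $w$ of \eqref{res} on $0\le\tau\le T$ with $w|_{\tau=0}\in C_0^\infty$ and $\|w|_{\tau=T}-g\|_{H^s}\le\epsilon$. By the equation, all $\tau$-derivatives of $w$ at $\tau=0$ are supported in a fixed interval $[-X_0,X_0]$. Taylor's formula gives
\[
\|w(\tau)\|_{H^k(\{|x|>X_0\})}\lesssim_{k,N}\tau^N\qquad\text{for all }k,N.
\]

For $X>X_0+1$ put $w_X=w(\tau,\cdot+X)$ and $\bar u_X=u+w_X$. The constants $M_k$ of $\bar u_X$ are bounded uniformly in $X$, and
\[
\cR(\bar u_X)=B(u,w_X)+B(w_X,u).
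\]
The part $\bar u$ of $u$ has norms $O(\tau^{-C})$ and is supported in $[-1,1]$, where $w_X$ is $O(\tau^N)$. The part $v$ is $O(\tau^N)$ everywhere. So $\|\cR(\bar u_X)\|_{H^k}\lesssim_{k,N}\tau^N$, uniformly in $X$. On each interval $[\delta,T]$, the functions $u(\tau)$ and $w(\tau)$ range over compact subsets of $H^{k+4}$. Hence $\cR(\bar u_X)\to0$ in $H^k$ as $X\to\infty$, uniformly on $[\delta,T]$. It follows that every constant $r_k$ of $\bar u_X$ tends to zero.

For large $X$, Proposition~\ref{exist} therefore applies on the whole interval $(0,T]$. It gives a solution $u_X$ with $\|u_X-u-w_X\|_{H^s}\le\epsilon$ on $(0,T]$. Its $L^\infty$ norm tends to infinity as $\tau\to0$. The required datum is $u_X(\tau=T,\cdot-X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
It suffices to approximate a given $f\in H^\infty$ whose solution exists for all $t>0$. Let $S_\lambda f=\lambda^2f(\lambda\,\cdot)$. For $\lambda\le1$ this operator has norm at most $\lambda^{3/2}$ on $H^s$, and it multiplies lifespans by $\lambda^{-5}$. Apply Lemma~\ref{glue} to $g=S_\lambda^{-1}f$ with $\epsilon=1$, and then apply $S_\lambda$. We obtain a datum with lifespan $\lambda^{-5}T$ whose distance from $f$ in $H^s$ is at most $\lambda^{3/2}(2+\|u^0\|_{H^s})$. Letting $\lambda\to0$ finishes the proof.
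\end{proof}

\end{document}
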